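\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{Edge universality and the Gumbel law for the non-Hermitian sum $A+UBU^*$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The eigenvalues of $A+UBU^*$, with $A,B$ deterministic non-Hermitian matrices and $U$ a Haar unitary matrix, are studied near a regular boundary point of the limiting spectrum. An asymptotic formula is obtained for all the correlation functions, valid from the boundary out into the region where the density is small. It is deduced that the edge statistics are those of the complex Ginibre ensemble, and that the rightmost eigenvalue has Gumbel fluctuations with explicit centring and scale. For $H+iUKU^*$ with $H,K$ Hermitian, the hypotheses are verified in all but countably many directions for a large class of limiting spectra.
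\end{abstract}

\section{Introduction}

The eigenvalues of an $N\times N$ matrix with independent complex Gaussian entries of variance $1/N$ fill the unit disc. Two laws describe them near its boundary. On the scale $N^{-1/2}$ they form the determinantal process with kernel \cite{FH99}
\begin{equation}\label{ker}
\mathcal K(u,u')=\frac1{2\pi}e^{u\bar u'-|u|^2/2-|u'|^2/2}\,{\rm erfc}\Big(\frac{u+\bar u'}{\sqrt2}\Big),
\end{equation}
where $\re u>0$ is the exterior. Further out they become independent, and the largest real part $x_{\max}$ has Gumbel fluctuations \cite{Be10,CESX22}.

Both laws hold for general independent, identically distributed entries \cite{CES21,CEX23}, and the first holds at regular edge points after a deterministic matrix is added \cite{LZ24,CCEJ24}. These results all need a summand with independent entries. The basic model without one is
\begin{equation}\label{X}
X=A+UBU^*,
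\end{equation}
where $A,B$ are deterministic and $U$ is Haar distributed on $U(N)$. For Hermitian $A,B$ the Tracy--Widom law at the edge was proved in \cite{JP21}. In the non-Hermitian case the boundary of the limiting spectrum can be computed \cite{BL01,BP26a}, and there is a heuristic prediction for how far the eigenvalues of invariant ensembles go beyond it \cite{BP26b}. To our knowledge neither of the two laws has been established for (\ref{X}), even when $A$ is Hermitian and $B$ is anti-Hermitian. We prove both.

Let $\tau=N^{-1}\Tr$ and $\|y\|_2^2=\tau(y^*y)$. We assume that $A$ and $B$ have bounded norms and converge in $*$-moments to $A_\infty$ and $B_\infty$, which we take to be free in a $C^*$-algebra with faithful trace $\tau$. Normality is not assumed. Put
\begin{equation}\label{ab}
a=\frac{\omega_1+\omega_2-z}{\omega_1-A}-1,\qquad b=\frac{\omega_1+\omega_2-z}{\omega_2-B}-1,\qquad \kappa=\|a\|_2^2\|b\|_2^2,
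\end{equation}
where the numbers $\omega_1,\omega_2$ solve the subordination equations
\begin{equation}\label{sub}
\tau(a)=\tau(b)=0 .
\end{equation}
The boundary is given by $\kappa=1$ \cite{BL01}. We call $z_*$ a \emph{regular edge point} if the following hold.
\begin{itemize}
\item[(R1)] For $A_\infty,B_\infty$ and $z=z_*$, (\ref{sub}) has a solution with $\kappa=1$. At this solution $(\omega_1-A)^{-1}$ and $(\omega_2-B)^{-1}$ are bounded uniformly in large $N$.
\item[(R2)] $A_\infty$ and $z_*-B_\infty$ are not both normal with spectra on a common line or circle.
\item[(R3)] The limiting function $\kappa_\infty(z)$ has non-zero gradient at $z_*$.
\end{itemize}
Condition (R2) excludes Hermitian problems and their M\"obius images. We will see that it makes $\kappa$ a smooth function of $z$ near $z_*$, both in the limit and for large $N$.

Our first result (Theorem \ref{T1}) is that the local statistics at every regular edge point are given by (\ref{ker}). The unit of length is $1/s$, where $s$ is of order $\sqrt N$ and is given explicitly by (\ref{gam}) below. The same theorem gives the correlations beyond the edge up to a factor $1+o(1)$. Our second result (Theorem \ref{T2}) applies when the spectrum has a single rightmost point, which is regular and has positive curvature. If $z_N$ is the corresponding point of the curve $\kappa=1$, and $\mathcal R$ the radius of curvature there, then
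\begin{equation}\label{gum}
\begin{gathered}
\Pr\Big(x_{\max}\le\re z_N+\frac{\sqrt L}{2s}+\frac{t}{2s\sqrt L}\Big)\to e^{-e^{-t}},\\
L=\log(s\mathcal R)-\tfrac52\log\log(s\mathcal R)-\log(8\pi^2).
\end{gathered}
\end{equation}

The correlations will be written as moments of a characteristic polynomial. For non-Hermitian matrices this device goes back to \cite{EKS94}. It was combined with duality formulas in \cite{MO23,LZ24} for matrices with a Gaussian component. Its use outside the support, where the constant term of the moment determines the tail of the extreme eigenvalue, appears in \cite{Fo12} for $\beta$-ensembles.

Section \ref{S2} gives the exact formula, which consists of an average over eigenvectors and an average over a unitary group. These are evaluated in Sections \ref{S3} and \ref{S4}, and combined in Section \ref{S5}. The rightmost eigenvalue is treated in Section \ref{S6}, where all the hypotheses are also verified for $H+iUKU^*$. An a priori estimate on the eigenvectors is proved in the Appendix. We do not treat orthogonal $U$, singular boundary points, or spectra with several rightmost points.

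\section{The correlations as moments of a characteristic polynomial}\label{S2}

Throughout, $N$ is large, $|\cdot|$ is the Euclidean (Frobenius) norm, and $c,C$ are positive constants independent of $N$.

\subsection{Reduction to a product of traceless matrices}

Direct multiplication shows that
\begin{equation}\label{fac}
1-aUbU^*=(\omega_1+\omega_2-z)(\omega_1-A)^{-1}(z-X)(\omega_2-UBU^*)^{-1}.
\end{equation}
The scalar factor is non-zero by (\ref{sub}). Neither the left side nor $\kappa$ changes under $(a,b)\mapsto(ta,b/t)$, so where $\kappa=1$ we can take $\|a\|_2=\|b\|_2=1$. With this normalization put
$$
a_2=\tau(a^2),\qquad a_3=\tau(a^2a^*),\qquad a_4=\tau((aa^*)^2),
$$
define $b_2,b_3,b_4$ likewise, and let $\chi=a_2b_2$.

For the limiting operators at $z_*$, condition (R2) implies
\begin{equation}\label{ND}
\|\alpha a^*a+\beta a+\bar\beta a^*+\alpha'\|_2^2+\|\alpha+\beta b^*+\bar\beta b+\alpha'b^*b\|_2^2\ge c(\alpha^2+\alpha'^2+|\beta|^2)
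\end{equation}
for real $\alpha,\alpha'$ and complex $\beta$. Indeed, if both terms on the left vanish, clearing denominators gives $\psi(A_\infty)=\psi(z_*-B_\infty)=0$, where (after absorbing $t$ in the coefficients)
$$
\psi(x)=\alpha\,y^*y+2\re\big(\beta(\omega_1-x)^*y\big)+\alpha'(\omega_1-x)^*(\omega_1-x),\qquad y=x+\omega_2-z_*.
$$
If the coefficients are not all zero, $\psi(x)=0$ makes $x$ normal with spectrum on a line or circle determined by $\psi$. Here we use that isometries are unitary when the trace is faithful. By cyclicity of the trace, (\ref{ND}) also holds with $aa^*,bb^*$ in place of $a^*a,b^*b$.

Taking $\alpha=\alpha'=0$, and noting that $|a_2|,|b_2|\le1$, gives
\begin{equation}\label{chi}
|a_2+\bar b_2|\le2-c,\qquad |1-\chi|\ge c.
\end{equation}
The Jacobian of (\ref{sub}) in $(\omega_1,\omega_2)$ is $(\chi-1)/(\omega_1+\omega_2-z)^2$. Hence (\ref{sub}) has a holomorphic solution on a fixed disc about $z_*$, in the limit and for large $N$. On this disc the eigenvalues of $X$ are the zeros of
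$$
p(z)=\det(1-a(z)Ub(z)U^*).
$$

Fix points $z_N\to z_*$ with $\kappa(z_N)=1$, and move $z_N$ to the origin. From now on $a,a',b,b'$ without argument are the values and derivatives at $0$. By taking $t=t_0e^{t_1z}$ above we arrange that
\begin{equation}\label{norm}
\|a\|_2=\|b\|_2=1,\qquad\tau(a^*a')=0.
\end{equation}
All traces of words in $a,a'$ and their adjoints converge as $N\to\infty$, and likewise for $b$. Thus (\ref{ND}) and (\ref{chi}) hold for large $N$. Define
\begin{equation}\label{gam}
\begin{gathered}
\lambda=\partial_z\kappa(0)=\tau(b^*b'),\qquad s=|\lambda|\sqrt{N/\gamma},\\
\gamma=a_4+b_4-2+2\re\frac{2a_3b_3+a_3^2b_2+a_2b_3^2}{1-\chi}.
\end{gathered}
\end{equation}
We have $|\lambda|\ge c$ by (R3), and $\gamma\ge c$ by Lemma \ref{LG} below. For points $z_1,\dots,z_k$ put
$$
m_{ij}=1-\tau(a(z_i)a(z_j)^*)\,\tau(b(z_i)b(z_j)^*),\qquad \Delta(z)=\prod_{i<j}(z_j-z_i).
$$
Then $m_{jj}=1-\kappa(z_j)$, and the Cauchy--Schwarz inequality gives
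\begin{equation}\label{CS}
\re m_{ij}\ge(m_{ii}+m_{jj})/2.
\end{equation}
Our asymptotic formulas will be uniform for $z_1,\dots,z_k$ in
$$
\mathcal W=\{z:\ |z|\le\ell N^{-1/4},\ -C_0\le\sqrt N(1-\kappa(z))\le\ell\},\qquad\ell=N^{1/100},
$$
with $k$ and $C_0$ fixed but arbitrary.

\subsection{Exact expressions}

The operator $M(z)(v,w)=(Uw-a(z)v,\ Ub(z)w-v)$ on $\mathbb C^{2N}$ has $|\det M(z)|=|p(z)|$. Let $z_1,\dots,z_k$ be distinct zeros with kernel vectors $(v_j,w_j)$, and suppose the $v_j$ are linearly independent. Write $(v_1,\dots,v_k)=V\Theta$ with $V^*V=1$ and $\Theta$ upper triangular, and put
$$
W=(w_1,\dots,w_k)\Theta^{-1},\qquad T=\Theta\diag(z_j)\Theta^{-1}=\diag(z_j)+T^\circ.
$$
Thus $T^\circ$ is strictly upper triangular. For a matrix function $f(z)=\sum f_nz^n$ write $f[V]=\sum f_nVT^n$. The eigenvector equations become
$$
U\eta=\xi,\qquad\xi=(a[V],V),\quad\eta=(W,b[W]),
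$$
where $\xi,\eta$ are $N\times2k$ matrices.

Put $G=\xi^*\xi$. Let $Y$ be the real vector formed from the entries of
$$
G-1,\qquad\eta^*\eta-1,\qquad V^*yV-\tau(y),\qquad W^*y'W-\tau(y').
$$
Here $y$ runs over the words of length $0$ to $4$ in $a,a'$ and their adjoints, and $y'$ over the corresponding words for $b$. The constraints $V^*V=1$ and $\xi^*\xi=\eta^*\eta$ are $5k^2$ real linear equations, which we write as $\Lambda Y=0$. The following is proved in the Appendix.

\begin{proposition}\label{Ploc}
For all $k$ and $\epsilon>0$ there is $\delta>0$ such that, with probability $1-O(e^{-cN})$, for any $k$ distinct zeros in $|z|<\delta$ and any choice of non-zero kernel vectors, the $v_j$ are linearly independent and $|T|,|Y|<\epsilon$.
\end{proposition}

Fix $\epsilon$ small, and then $\delta$ much smaller. Let $\rho_{(k)}$ be the mean density of ordered $k$-tuples of distinct simple zeros in $|z|<\delta$ for which $|T|,|Y|<\epsilon$.

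In the next formula $\E$ refers to matrices $V,W$ with independent complex Gaussian entries of variance $1/N$. Let $\Sigma/N$ be the covariance of $Y$ under this law at $T=0$. We have
\begin{equation}\label{cov}
{\rm Cov}\big(\Tr hV^*yV,\ \Tr h'V^*y'V\big)=N^{-1}\tau(yy')\Tr hh'.
\end{equation}
Expanding in an orthonormal basis of Hermitian $k\times k$ matrices therefore splits $\Sigma$ into $k^2$ copies of the case $k=1$. In that case $N$ times the variance of a combination of the constraints is the left side of (\ref{ND}), with a scalar $h$ added in the first norm. The traces of the two operators then differ by $h$. Hence
\begin{equation}\label{nd2}
\Lambda\Sigma\Lambda^T\ge c .
\end{equation}

\begin{proposition}\label{Pex}
On $|z_j|<\delta$, the $k$-point correlation measure of the eigenvalues differs from $\rho_{(k)}\prod d^2z_j$ by a positive measure of mass $O(e^{-cN})$. Furthermore
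\begin{equation}\label{ex}
\rho_{(k)}=C_{N,k}|\Delta(z)|^2\int_{|T|<\epsilon}dT^\circ\ \E\Big[\delta(\Lambda Y)\mathbf 1_{|Y|<\epsilon}\,e^{N(\Tr G-2k-\log\det G)}(\det G)^{2k}F\Big],
\end{equation}
where $C_{N,k}\sim(2/\pi)^k(\pi/N)^{2k^2}$ and
$$
F=\Big\langle\prod_{j=1}^k|q(z_j)|^2\Big\rangle_{U\eta=\xi},\qquad q(z)=\frac{p(z)}{\prod_j(z-z_j)}.
$$
The last average is over Haar measure conditioned on $U\eta=\xi$. Delta functions of Hermitian matrices refer to the measure $\prod_idG_{ii}\prod_{i<j}d^2G_{ij}$.
\end{proposition}

\begin{proof}
For $|T|,|Y|<\epsilon$ the Gram matrix of the gradients of the constraints in $(V,W)$ is $4\Lambda\Sigma\Lambda^T+O(\epsilon)$, and so is invertible. Variations of $U$ give all variations of $U\eta$ which preserve its Gram matrix. Thus $(U,V,W)\mapsto(U\eta-\xi,V^*V-1)$ is a submersion at its zeros in this region. All the delta functions below are therefore smooth measures on submanifolds, and the manipulations are instances of the coarea formula.

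Take $k=1$. By Sard's theorem, almost surely ${\rm ran}\,M(z)+\mathbb CM'(z)(v,w)=\mathbb C^{2N}$ at each zero in the region, so these zeros are simple. As there are at most $N^k$ tuples, the first assertion follows from Proposition \ref{Ploc}.

At a simple zero $z_1$, reducing $M(z)$ to diagonal form shows that
$$
\frac1\pi\int dv\,dw\ \delta(|v|^2-1)\,\delta\big(M(z)(v,w)\big)\,|p'(z)|^2=\delta(z-z_1).
$$
This remains true with $|v|$ replaced by any seminorm not vanishing on the kernel vector. We take the product of $k$ such identities, using for $v_j$ its distance from the span of $v_1,\dots,v_{j-1}$. Then $\Theta$ is unipotent, and the measure becomes
$$
\delta(V^*V-1)\,\delta(U\eta-\xi)\,dV\,dW\,d\Theta.
$$
Since $T_{ij}=(z_j-z_i)\Theta_{ij}$ plus terms involving entries nearer the diagonal, $d\Theta=|\Delta|^{-2}dT^\circ$. Also $\prod|p'(z_j)|^2=|\Delta|^4\prod|q(z_j)|^2$.

The matrix $U\eta$ is uniformly distributed among matrices with Gram matrix $\eta^*\eta$. The Wishart Jacobian therefore gives
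$$
\langle\delta(U\eta-\xi)\rangle=\pi^{-2kN}\,\Gamma_{2k}(N)\,(\det G)^{2k-N}\,\delta(\xi^*\xi-\eta^*\eta),
$$
with $\Gamma_{2k}(N)=\pi^{k(2k-1)}\prod_{j=0}^{2k-1}\Gamma(N-j)$. On the constraint set $|V|^2+|W|^2=\Tr G$, so $dV\,dW$ is $(\pi/N)^{2kN}e^{N\Tr G}$ times the Gaussian measure. This proves (\ref{ex}) with $C_{N,k}=\pi^{-k}(e/N)^{2kN}\Gamma_{2k}(N)$. Stirling's formula gives the stated form.
\end{proof}

\section{The average over the eigenvectors}\label{S3}

We first replace $Y$ by a Gaussian vector. This leads to the following integral.

\begin{lemma}\label{LG}
Let $(x,r)$ and $(y,r')$ be independent centred Gaussian vectors in $\mathbb C\times\mathbb R$, whose second moments are those of $(a,a^*a-1)$ and $(b^*,b^*b-1)$ under $\tau$. Then $\gamma\ge c$, and for real $\zeta$
\begin{equation}\label{G1}
\E\big[\delta(r+r'+\zeta)\,\delta(x-y)\,e^{|x|^2}\big]=\frac1{\pi|1-\chi|}\frac{e^{-\zeta^2/2\gamma}}{\sqrt{2\pi\gamma}}.
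\end{equation}
\end{lemma}

\begin{proof}
By (\ref{ND}) with $\alpha'=-\alpha$, the covariance of $(r+r',x-y)$ is at least $c$. In the exponential we may replace $x$ by $(x+y)/2$. The variance of the latter in any real direction is at most $(2+|a_2+\bar b_2|)/8\le1/2-c$, and conditioning only reduces it. So the left side of (\ref{G1}) is a Gaussian function of $\zeta$. Its variance is at least that of $r+r'$ given $x=y$, and so at least $c$.

To compute it, insert the Fourier representation
$$
\delta(x-y)e^{|x|^2}=\pi^{-3}\iint e^{-|u+v|^2+ux+\bar v\bar x+vy+\bar u\bar y}\,d^2u\,d^2v.
$$
For real $t$ this gives
\begin{align*}
\E\big[e^{t(r+r')}\delta(x-y)e^{|x|^2}\big]&=\pi^{-3}e^{t^2(a_4+b_4-2)/2}\Big|\int e^{-|u|^2+a_2u^2/2+b_2\bar u^2/2+t(a_3u+b_3\bar u)}d^2u\Big|^2\\
&=\frac{e^{\gamma t^2/2}}{\pi|1-\chi|},
\end{align*}
where the integral converges by (\ref{chi}).
\end{proof}

Let $\bar Y=\E Y$ and $\nu(f)=\E[\delta(\Lambda Y)f(Y)]$; both depend on $T$. Define $\nu^{\rm G}$ in the same way from a Gaussian vector with mean $\bar Y$ and covariance $\Sigma/N$. Since $a(z)$ and $b(z)$ are traceless,
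$$
\E\,\xi^*\xi=\diag(1+\zeta_a,1),\qquad\E\,\eta^*\eta=\diag(1,1+\zeta_b)
$$
for Hermitian $k\times k$ matrices $\zeta_a,\zeta_b$. Put $\zeta=\zeta_a+\zeta_b$ and $\phi(Y)=|G-1|^2/2$. On the constraint set $\phi=|W^*W-1|^2/2+|V^*a[V]|^2$.

In the Gaussian model $V^*V$ and $W^*W$ are independent of the quadratic forms of traceless matrices. The density of $V^*V$ at $1$ is $c_kN^{k^2/2}$, where $c_k=2^{-k/2}\pi^{-k^2/2}$. The density of $W^*W$ times $e^{N|W^*W-1|^2/2}$ equals the same constant. Integrating over $W^*W$ merges the two diagonal block constraints, and leaves $k^2$ copies of (\ref{G1}). Thus
\begin{equation}\label{J}
J:=\nu^{\rm G}(e^{N\phi})=c_k^3N^{5k^2/2}\big(\pi|1-\chi|\sqrt\gamma\big)^{-k^2}e^{-N\Tr\zeta^2/2\gamma}.
\end{equation}
The integral also converges for the limiting $\Sigma$. Hence $e^{N\phi}\nu^{\rm G}/J$ is a Gaussian probability measure with mean $O(|\bar Y|)$ and covariance $O(1/N)$.

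\begin{lemma}\label{Lcmp}
For $\epsilon,\vartheta$ small and $|T|<\epsilon$,
\begin{equation}\label{up}
\nu\big(\mathbf 1_{|Y|<\epsilon}\,e^{N\phi+N\vartheta|Y|^2}\big)\le Ce^{C(\epsilon+\vartheta)N|\bar Y|^2}J,
\end{equation}
with $C$ independent of $\epsilon,\vartheta$. If $|T|=O(\ell N^{-1/4})$ and $|\bar Y|=O(N^{-9/20})$, then
\begin{equation}\label{as}
\nu\big(\mathbf 1_{|Y|\le N^{-2/5}}\,e^{N\phi}\big)\sim J.
\end{equation}
\end{lemma}

\begin{proof}
For a small real vector $\theta$ put $r=|\theta|+|\bar Y|$. We claim that
\begin{equation}\label{tilt}
\nu(e^{N\theta\cdot Y})\le Ce^{CNr^2(r+|T|)}\,\nu^{\rm G}(e^{N\theta\cdot Y}),
\end{equation}
and that $\nu(e^{N\theta\cdot Y})\sim\nu^{\rm G}(e^{N\theta\cdot Y})$ when $r=O(N^{-2/5})$ and $|T|=O(\ell N^{-1/4})$.

Adding an element of the range of $\Lambda^T$ to $\theta$ changes neither integral. By (\ref{nd2}) we can therefore assume $\Lambda(\bar Y+\Sigma\theta)=0$ and $|\theta|\le Cr$. Up to constants, the entries of $Y$ are quadratic forms of bounded norm, so
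$$
N^{-1}\log\E e^{N\theta\cdot Y}=\theta\cdot\bar Y+\tfrac12\theta\cdot\Sigma\theta+O(r^2(r+|T|)).
$$
Under the tilted law $(V,W)$ is again Gaussian. The vector $\sqrt N\Lambda Y$ has mean $O(\sqrt Nr(r+|T|))$ and covariance $\Lambda\Sigma\Lambda^T+O(r+|T|)$. By (\ref{nd2}) each unit combination of the constraint forms has at least $cN$ eigenvalues of modulus at least $c$. The characteristic function of $\sqrt N\Lambda Y$ at $t$ is thus bounded by $(1+c|t|^2/N)^{-cN}$. By Fourier inversion its density at $0$ is bounded, and in the stated range is asymptotic to the Gaussian value. This proves the claim.

Now write $\phi+\vartheta|Y|^2=|\Gamma Y|^2/2$. Then $e^{N|\Gamma Y|^2/2}=\E_he^{Nh\cdot\Gamma Y}$, with $h$ a real Gaussian vector of covariance $1/N$. If $|Y|\le r$, the restriction $|h|\le Cr$ loses only a fraction $O(e^{-cNr^2})$ of this average. Take $r=\epsilon$, apply (\ref{tilt}) and integrate over $h$. This bounds the left side of (\ref{up}) by
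$$
Ce^{C\epsilon N|\bar Y|^2}\nu^{\rm G}\big(e^{N\phi+C(\epsilon+\vartheta)N|Y|^2}\big),
$$
and (\ref{up}) follows from the remark below (\ref{J}).

For (\ref{as}) take $\vartheta=0$ and $r=N^{-2/5}$, and let $f(Y)\le e^{N\phi}$ be the restricted average over $h$. The claim gives $\nu(f)\sim\nu^{\rm G}(f)\sim J$. The part $r<|Y|<\epsilon$ of $\nu(f)$ is $o(J)$, by (\ref{up}) with a fixed $\vartheta>0$. On $|Y|\ge\epsilon$ insert $\sum_{i,\pm}e^{Nr(\pm Y_i-c\epsilon)}\ge1$ and use (\ref{tilt}). This bounds that part by $e^{-cN^{3/5}}=o(J)$.
\end{proof}

\begin{proposition}\label{PB}
For $z_j\in\mathcal W$, the right side of (\ref{ex}) with the factors $|\Delta|^2$ and $F$ omitted is asymptotic to
\begin{equation}\label{B}
\Big(\frac{\sqrt N}{\pi\sqrt{2\pi\gamma}}\Big)^k|1-\chi|^{-k^2}|\lambda|^{-k(k-1)}e^{-N\sum_jm_{jj}^2/2\gamma}.
\end{equation}
The part with $|T^\circ|>N^{-9/20}$ or $|Y|>N^{-2/5}$ contributes $O(e^{-cN^{1/10}})$.
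\end{proposition}

\begin{proof}
By (\ref{norm}), $\|a(z_j)\|_2^2=1+O(|z_j|^2)$. Hence
\begin{gather*}
|\bar Y|\le C(|T^\circ|+\ell^2N^{-1/2}),\\
\zeta=-\diag(m_{jj})+\lambda T^\circ+\bar\lambda T^{\circ*}+O(|T^\circ||T|+\ell^4/N).
\end{gather*}
Also $\Tr G-2k-\log\det G=\phi+O(|Y|^3)$. On $|Y|<\epsilon$ this is at most $\phi+\vartheta|Y|^2/2$, with $\vartheta$ a fixed multiple of $\epsilon$.

If $|T^\circ|>N^{-9/20}$ then $\Tr\zeta^2\ge c|T^\circ|^2$, and (\ref{up}) bounds the integrand by $N^Ce^{-cN|T^\circ|^2}$. For the remaining $T^\circ$, (\ref{up}) shows that $|Y|>N^{-2/5}$ contributes $O(e^{-cN^{1/5}})$. On what is left, (\ref{as}) applies and
$$
\Tr\zeta^2=\sum_jm_{jj}^2+2|\lambda|^2|T^\circ|^2+o(1/N).
$$
The integral over $T^\circ$ gives $(\pi\gamma/N|\lambda|^2)^{k(k-1)/2}$. Together with (\ref{J}) and $C_{N,k}$ this is (\ref{B}).
\end{proof}

\section{The average over the unitary group}\label{S4}

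Define
\begin{gather*}
I=\int_{\mathbb C^{k\times k}}\exp\Big(-N\sum_{i,j}m_{ij}|Q_{ij}|^2-\frac{N\gamma}2\Tr(QQ^*)^2\Big)dQ,\\
\mathcal E=\prod_{i,j}\big(N|m_{ij}|+\sqrt N\big)^{-1}.
\end{gather*}

\begin{proposition}\label{PF}
For $z_j\in\mathcal W$, $\Lambda Y=0$ and $|T|,|Y|<\epsilon$, we have $I=O(\mathcal E)$ and
$$
F=|\lambda|^{2k^2}|1-\chi|^{k^2}(N/\pi)^{k^2}\Big(I+O\big(|Y|+|T|+N^{-1/4}\big)\mathcal E\Big).
$$
\end{proposition}

The proof occupies the rest of this section.

\subsection{A duality formula}

Put
$$
\mathcal U=\begin{pmatrix}0&U\\U^*&0\end{pmatrix},\quad D(z)=\begin{pmatrix}a(z)&0\\0&b(z)\end{pmatrix},\quad\Phi=\begin{pmatrix}V\\W\end{pmatrix},\quad\Phi_0=\begin{pmatrix}V\\0\end{pmatrix}.
$$
Then $p=\det(1-D\mathcal U)$ and $\mathcal UD[\Phi]=\Phi$. Consequently $(1-D(z)\mathcal U)D[\Phi]=-\Xi(z)(z-T)$, where $\Xi(z)=\sum_nD_n\Phi(z^n-T^n)(z-T)^{-1}$ is bounded and does not involve $U$. Since $\Phi_0^*\Phi=1$, taking Schur complements gives
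\begin{equation}\label{bord}
q=\det\begin{pmatrix}1-D\mathcal U&\Xi\\\Phi_0^*\mathcal U&0\end{pmatrix},\qquad\bar q=\det\begin{pmatrix}1-D^*\mathcal U&\Phi_0\\\Xi^*\mathcal U&0\end{pmatrix}.
\end{equation}
Under the conditioning, $U$ is the sum of $U_0=\xi G^{-1}\eta^*$ and a Haar unitary map between the orthogonal complements of the columns of $\eta$ and of $\xi$. These complements have dimension $n=N-2k$. Let $P_\eta,P_\xi$ be the projections on them, and form $\mathcal U_0$ from $U_0$.

The fermionic colour-flavour transformation of Zirnbauer \cite{Zi96} (see also \cite[Section 1]{FK07}), after integration over the anticommuting variables, states the following. For $U$ Haar distributed on $U(n)$, and matrices $C_0,\dots,C_4$ of compatible sizes,
\begin{multline*}
\big\langle\det\big(C_0+C_1(U\otimes1_m)C_2+C_3(U^*\otimes1_m)C_4\big)\big\rangle\\
=\int\det\big(C_0-C_1(1_n\otimes Z)C_4+C_3(1_n\otimes Z^*)C_2\big)\,d\sigma(Z).
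\end{multline*}
Here $d\sigma$ is the probability measure on $\mathbb C^{m\times m}$ proportional to $\det(1+ZZ^*)^{-n-2m}dZ$.

Apply this with $m=2k$ to the direct sum of the matrices (\ref{bord}) at $z_1,\dots,z_k$. It gives
\begin{equation}\label{dual}
F=(1+O(1/N))\,(N/\pi)^{4k^2}\int\det\mathcal N(Z)\,\det(1+ZZ^*)^{-n-4k}\,dZ,
\end{equation}
where $\mathcal N(Z)$ is that direct sum with $\mathcal U\otimes1$ replaced by $\mathcal U_0\otimes1+\diag(-P_\xi\otimes Z,P_\eta\otimes Z^*)$. Let
$$
\mathbf a=\diag(a(z_1),\dots,a(z_k),a(z_1)^*,\dots,a(z_k)^*),
$$
with diagonal blocks $\mathbf a_f$, and define $\mathbf b$ likewise. Then $\mathcal N(Z)$ differs from $\diag(1+\mathbf aZ,1-\mathbf bZ^*,1)$ by a matrix of bounded rank.

\subsection{Localization of the integral}

Absorb $\det(1+ZZ^*)^{-n}$ into $\mathcal N$, by multiplying on the right by $(1+Z^*Z)^{-1/2}$ on the range of $P_\xi$ and by $(1+ZZ^*)^{-1/2}$ on the range of $P_\eta$. The resulting matrix $\mathcal M$ is bounded uniformly in $Z$, and the remaining measure $\det(1+ZZ^*)^{-4k}dZ$ is finite. Let $\Pi$ be the projection of $\mathbb C^{4k}$ on the graph of $Z$. Up to a matrix of bounded norm and rank,
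$$
\mathcal M\mathcal M^*=\diag\big((1,\mathbf a)\Pi(1,\mathbf a)^*,\ (\mathbf b,1)(1-\Pi)(\mathbf b,1)^*,\ 1\big).
$$

Let $\Omega_f$ be the $2\times2$ submatrix of $\Pi$ with indices $f,f+2k$, minus $\diag(1,0)$. The diagonal blocks of the right side, minus the identity, are $(1,\mathbf a_f)\Omega_f(1,\mathbf a_f)^*$ and $-(\mathbf b_f,1)\Omega_f(\mathbf b_f,1)^*$. Therefore
$$
\Tr(\mathcal M\mathcal M^*-1)=N\sum_f\big((\|\mathbf a_f\|_2^2-1)|(\Omega_f)_{22}|+(\|\mathbf b_f\|_2^2-1)|(\Omega_f)_{11}|\big)+O(1),
$$
while (\ref{ND}) gives $|\mathcal M\mathcal M^*-1|^2\ge cN\sum_f|\Omega_f|^2-C$. Now use
\begin{equation}\label{AG}
|\det\mathcal M|^2\le\exp\big(\Tr(\mathcal M\mathcal M^*-1)-c|\mathcal M\mathcal M^*-1|^2\big).
\end{equation}
For $z_j\in\mathcal W$ the trace is $o(N)$. Also $\sum_f(\Omega_f)_{22}=\Tr ZZ^*(1+ZZ^*)^{-1}$. So the complement of any fixed neighbourhood of $Z=0$ contributes $O(e^{-cN})$ to (\ref{dual}).

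For later use, note that (\ref{AG}) also gives, without the restriction to $\mathcal W$,
\begin{equation}\label{Fcr}
F\le N^C\quad\text{if all }\|a(z_j)\|_2,\|b(z_j)\|_2\le1.
\end{equation}

Near $Z=0$ the integrand of (\ref{dual}) is $h(Z)e^{-NS(Z)}$, where
$$
S=\log\det(1+ZZ^*)-N^{-1}\Tr\log(1+\mathbf aZ)-N^{-1}\Tr\log(1-\mathbf bZ^*).
$$
As the perturbation has bounded rank, both $h$ and $S$ are bounded and holomorphic in a fixed complex neighbourhood of $0$ in the real coordinates of $Z$.

We need the value $h(0)$. The derivation of (\ref{bord}) applies equally to $\mathcal U_0$. Hence $h(0)=\prod|q_0(z_j)|^2$, where
$$
q_0(z)\prod_j(z-z_j)=\det\big(1_{2k}-G^{-1}\xi^*a(z)\xi\,G^{-1}\eta^*b(z)\eta\big).
$$
To first order in $z$, and with errors $O(|Y|+|T|)$ in the coefficients, the matrix on the right is $1_k$ tensored with
\begin{multline*}
1-\begin{pmatrix}*&\tau(a^*a(z))\\\tau(a(z)a)&0\end{pmatrix}\begin{pmatrix}0&\tau(b(z)b)\\\tau(b^*b(z))&*\end{pmatrix}\\
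=\begin{pmatrix}-\lambda z+O(z^2)&*\\0&1-\chi+O(z)\end{pmatrix}.
\end{multline*}
Now $q_0(z_j)$ is a divided difference of order $k$ of the determinant, so it is within $O(|T|)$ of the coefficient of $z^k$. It follows that
\begin{equation}\label{h0}
h(0)=|\lambda(1-\chi)|^{2k^2}+O(|Y|+|T|).
\end{equation}

\subsection{Asymptotic evaluation}

Use $k\times k$ blocks to write
$$
Z=\begin{pmatrix}E&Q+R\\R^*-Q^*&E'\end{pmatrix},\qquad dZ=4^{k^2}dE\,dE'\,dR\,dQ.
$$
Since $a(z),b(z)$ are traceless, $S$ has no linear term. When all $z_j=0$, Taylor expansion gives
\begin{align*}
S={}&4|R|^2+\tfrac12(a_4+b_4-2)\Tr(QQ^*)^2\\
&+|E|^2+\tfrac12a_2\Tr E^2+\tfrac12b_2\Tr E^{*2}+\Tr\big((a_3E-b_3E^*)QQ^*\big)\\
&+|E'|^2+\tfrac12\bar a_2\Tr E'^2+\tfrac12\bar b_2\Tr E'^{*2}+\Tr\big((\bar a_3E'-\bar b_3E'^*)Q^*Q\big)+\cdots.
\end{align*}
The omitted terms have weight at least six if $Q,E,E',R$ have weights $1,2,2,3$.

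By (\ref{chi}) the quadratic form in $E,E',R$ has positive definite real part. Its Gaussian integral, including the factor $4^{k^2}$, is $(\pi/N)^{3k^2}|1-\chi|^{-k^2}$. At the stationary point, where $E$ and $E^*$ are independent variables, we have to leading order
$$
E=\frac{b_3+a_3b_2}{1-\chi}QQ^*,\qquad E^*=-\frac{a_3+a_2b_3}{1-\chi}QQ^*,\qquad R=O(|Q|^3).
$$
For $E'$ the coefficients are conjugated and $Q^*Q$ replaces $QQ^*$. The stationary value is thus $\frac\gamma2\Tr(QQ^*)^2+O(|Q|^6)$.

For general $z_j$ put $\alpha=\tau(a(z_i)a(z_j)^*)$ and $\beta=\tau(b(z_i)b(z_j)^*)$. The quadratic terms involving $Q_{ij},R_{ij}$ are
$$
(2-\alpha-\beta)|Q_{ij}|^2+(2+\alpha+\beta)|R_{ij}|^2+(\alpha-\beta)(Q_{ij}\bar R_{ij}-\bar Q_{ij}R_{ij}).
$$
Eliminating $R_{ij}$ leaves $4m_{ij}|Q_{ij}|^2/(2+\alpha+\beta)$. The stationary value is even in $Q$, because $S$ is invariant under conjugation of $Z$ by $\diag(1_k,-1_k)$. It therefore equals
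$$
S_1(Q)=\sum_{i,j}m_{ij}(1+O(|T|))|Q_{ij}|^2+\frac\gamma2\Tr(QQ^*)^2+O(|T||Q|^4+|Q|^6).
$$
Apply Laplace's method in $E,E',R$, with the real coordinates of $Q$ as holomorphic parameters. For a small fixed $\delta_1$ this gives
\begin{equation}\label{FQ}
F=(N/\pi)^{k^2}|1-\chi|^{-k^2}\int_{|Q|\le\delta_1}h_1(Q)e^{-NS_1(Q)}dQ+O(e^{-cN}),
\end{equation}
where $h_1$ is holomorphic and $h_1=h(0)+O(|T|+|Q|+1/N)$.

The $m_{ij}$ may have imaginary parts much larger than their real parts, so (\ref{FQ}) is oscillatory. We multiply both real coordinates of $Q_{ij}$ by $e^{\pm i\varphi}$, with $\varphi$ small and fixed, and with sign opposite to that of ${\rm Im}\,m_{ij}$. During this deformation the quartic term keeps real part at least $c|Q|^4$. As $m_{ij}\to0$, the boundary $|Q|=\delta_1$ contributes $O(e^{-cN})$.

By (\ref{CS}), $\re(e^{\pm2i\varphi}m_{ij})\ge c|m_{ij}|-CN^{-1/2}$. Since $C\sqrt N|Q|^2\le cN|Q|^4+C'$, on the new contour we have
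$$
|e^{-NS_1}|\le C\exp\Big(-c\sum_{i,j}(N|m_{ij}|+\sqrt N)|Q_{ij}|^2-cN|Q|^4\Big).
$$
The same deformation and bound apply to $I$, so $I=O(\mathcal E)$. Integrating the error terms of $S_1$ and $h_1$ against this bound gives $O(|T|+N^{-1/4})\mathcal E$. With (\ref{h0}), this proves Proposition \ref{PF}.

\section{Correlations at and beyond the edge}\label{S5}

Propositions \ref{Pex}, \ref{PB} and \ref{PF} combine to give, uniformly for $z_j\in\mathcal W$,
\begin{equation}\label{main}
\rho_{(k)}=\Big(\frac{|\lambda|^2\sqrt N}{\pi\sqrt{2\pi\gamma}}\Big)^k|\Delta(\lambda z)|^2\,e^{-N\sum_jm_{jj}^2/2\gamma}\Big(\frac N\pi\Big)^{k^2}\big(I+o(\mathcal E)\big).
\end{equation}
The discarded part in Proposition \ref{PB} is absorbed in the error, because $F\le N^C$ there and $Nm_{jj}^2\le N^{1/50}$.

\begin{theorem}\label{T1}
Let $z_*$ be a regular edge point, and let $z_N\to z_*$ with $\kappa(z_N)=1$.

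{\rm(i)} As $z$ runs over the eigenvalues of $A+UBU^*$, the points $u=-\lambda\sqrt{N/\gamma}\,(z-z_N)$ converge in distribution to the determinantal process with kernel {\rm(\ref{ker})}.

{\rm(ii)} Up to a measure of mass $O(e^{-cN})$, the $k$-point correlation function satisfies
\begin{equation}\label{out}
\rho_{(k)}(z_1,\dots,z_k)\sim\prod_{j=1}^k\frac{|\lambda|^2\sqrt N}{\pi\sqrt{2\pi\gamma}}\,\frac{e^{-N(1-\kappa(z_j))^2/2\gamma}}{1-\kappa(z_j)}\ \prod_{i<j}\Big|\frac{\lambda(z_i-z_j)}{m_{ij}}\Big|^2
\end{equation}
uniformly for $z_j\in\mathcal W$ with $\sqrt N\min_j(1-\kappa(z_j))\to\infty$.
\end{theorem}

\begin{proof}
For bounded $u_j$ we have $m_{ij}=\sqrt{\gamma/N}(u_i+\bar u_j)+O(1/N)$. Rescale $Q$ by $(N\gamma)^{-1/4}$ and pass to its singular value decomposition. The Harish-Chandra--Itzykson--Zuber formula for the two unitary factors, followed by Andr\'eief's identity, gives
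$$
(N\gamma)^{k^2/2}I\to\frac{\pi^{k^2}}{|\Delta(u)|^2}\det\Big[\int_0^\infty e^{-(u_i+\bar u_j)t-t^2/2}dt\Big]_{i,j=1}^k.
$$
The constant is fixed by omitting the quartic term, when the identity reduces to Cauchy's determinant. Now
$$
\int_0^\infty e^{-xt-t^2/2}dt=\sqrt{\pi/2}\,e^{x^2/2}{\rm erfc}(x/\sqrt2),
$$
so (\ref{main}) becomes $s^{-2k}\rho_{(k)}\to\det[\mathcal K(u_i,u_j)]$, locally uniformly. These correlations determine the process, which proves (i).

In (ii), $\sqrt N|m_{ij}|\to\infty$ by (\ref{CS}). Dominated convergence on the rotated contour gives $I\sim\prod_{i,j}\pi/(Nm_{ij})$, which is of order $\mathcal E$. Substitution in (\ref{main}) gives (\ref{out}).
\end{proof}

Further out we need only the bound
\begin{equation}\label{crude}
\rho_{(1)}(z)\le N^Ce^{-cN(1-\kappa(z))^2}\qquad(|z|<\delta,\ \kappa(z)\le1).
\end{equation}
To prove it, replace $(a,b,w)$ by $(ta,b/t,tw)$, with the constant $t=1+O(|z|)$ chosen so that $\|a(z)\|_2=\|b(z)\|_2\le1$. The old condition $|Y|<\epsilon$ implies $|Y|<2\epsilon$ in the new variables, and $N$ times the covariance of $Y$ is still $\Sigma+O(|z|)$. Now $\bar Y=O(1-\kappa)$ and $\zeta=2(\sqrt\kappa-1)$. So (\ref{crude}) follows from (\ref{ex}), (\ref{up}) and (\ref{Fcr}).

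The constants can be tested on $A_\infty=x_1$, $B_\infty=ix_2$, with $x_1,x_2$ semicircular of variance $1/2$. The sum is then circular, so we should find $s^2\sim N$. Here $\kappa=(2|z|^2-1)^{-2}$, and at $z=1$
$$
\lambda=-4,\qquad(a_2,a_3,a_4)=(1,4,25),\qquad(b_2,b_3,b_4)=(-\tfrac13,0,1).
$$
Thus (\ref{gam}) gives $\gamma=24-8=16=|\lambda|^2$, as required.

\section{Distribution of the rightmost eigenvalue}\label{S6}

\begin{theorem}\label{T2}
Let $z_*$ be a regular edge point satisfying the following two conditions.
\begin{itemize}
\item[\rm(a)] Near $z_*$ the set $\kappa_\infty\ge1$ lies in $\re z\le\re z_*$, and its boundary has non-zero curvature at $z_*$.
\item[\rm(b)] For each $\delta>0$ there is $\delta'>0$ such that, with probability tending to one, all eigenvalues with $|z-z_*|\ge\delta$ have $\re z\le\re z_*-\delta'$.
\end{itemize}
Let $z_N$ be the rightmost point near $z_*$ of the curve $\kappa=1$, and let $\mathcal R$ be the radius of curvature there. Then {\rm(\ref{gum})} holds for all real $t$. More precisely, the number of eigenvalues to the right of the threshold in {\rm(\ref{gum})} converges to a Poisson variable with mean $e^{-t}$.
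\end{theorem}

\begin{proof}
With $z=z_N+x+iy$ we have
$$
1-\kappa(z)=2|\lambda|d+O(x^2+|xy|+|y|^3),\qquad d=x+\frac{y^2}{2\mathcal R}.
$$
Thus $1-\kappa\ge c(x+y^2)$ for $x\ge0$ in a small disc. In the part of this half disc outside $\mathcal W$ we have $1-\kappa\ge c\ell N^{-1/2}$, and by (\ref{crude}) it contains no eigenvalue with probability tending to one. By (b) it remains to count the eigenvalues in $\mathcal W$ with $x>x_t$, where $2sx_t=\sqrt L+t/\sqrt L$.

On this set (\ref{out}) gives $\rho_{(1)}\sim(2\pi)^{-3/2}(s/d)e^{-2s^2d^2}$. By Laplace's method its integral is asymptotic to
$$
\frac{\sqrt{s\mathcal R}}{16\pi}(sx_t)^{-5/2}e^{-2s^2x_t^2}\to e^{-t}.
$$
Under the normalized density, $y$ is asymptotically Gaussian on the scale $(N\log N)^{-1/4}$.

Next, $m_{ij}=m_{jj}-(\lambda+o(1))(z_i-z_j)$, while $m_{jj}\le2|m_{ij}|$ by (\ref{CS}). So the pair factors in (\ref{out}) are bounded. They tend to $1$ when $|z_i-z_j|\ge N^{-1/3}$, which excludes only a fraction $o(1)$ of the product measure. The $k$-th factorial moment of the count therefore tends to $e^{-kt}$ for every $k$, and the Poisson limit follows.
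\end{proof}

For $s=\sqrt N$ and $\mathcal R=1$ we get $L=\frac12(\log N-5\log\log N-\log(2\pi^4))$. This is the constant found for the Ginibre ensemble in \cite{CESX22}.

We now give a class of matrices for which all the hypotheses can be verified. Call a probability measure $\mu$ \emph{admissible} if it has no atoms, its support is a compact interval, and $\int(x-t)^{-2}d\mu(x)=\infty$ for each $t$ in the support. It is enough that $\mu$ have a density bounded below by a multiple of the distance to the endpoints. The uniform, semicircle and arcsine laws are examples.

\begin{corollary}
Let $H,K$ be Hermitian, with eigenvalue distributions converging to admissible measures $\mu_1,\mu_2$, and with extreme eigenvalues converging to the ends of the supports. Let $X=H+iUKU^*$.

Every point at which a supporting line touches the limiting spectrum is a regular edge point, so Theorem \ref{T1} applies there. For all but countably many $\varphi$, Theorem \ref{T2} applies to $e^{-i\varphi}X$.
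\end{corollary}

\begin{proof}
Here $a,b,\kappa$ refer to the limit, as defined in (\ref{ab}). Let $\mathcal S$ be the spectrum of $A_\infty+B_\infty$, and let $I_1,I_2$ be the segments forming the spectra of $A_\infty,B_\infty$. For free centred elements, $ab$ has spectral radius $\|a\|_2\|b\|_2$ \cite[Proposition 4.1]{HL00}. By (\ref{fac}), $\kappa<1$ then implies $z\notin\mathcal S$. If $\kappa=1$, the powers of $ab$ are orthonormal in $L^2(\tau)$. So $1$ is an approximate eigenvalue of $ab$, and $z\in\mathcal S$.

Consider the solutions $(z,\omega_1,\omega_2)$ of (\ref{sub}) with $\omega_j\notin I_j$ and $\kappa\le1$. We claim that their projection to $z$ is proper. With $g=1/(\omega_1+\omega_2-z)$,
$$
g=\int\frac{d\mu_1(x)}{\omega_1-x},\qquad\|a\|_2^2=|g|^{-2}\int\frac{d\mu_1(x)}{|\omega_1-x|^2}-1.
$$
As $\omega_1\to t\in I_1$ the last integral diverges, by Fatou's lemma. Split the first integral near $t$ and use the Cauchy--Schwarz inequality. Since $\mu_1$ has no atoms, this shows that $\|a\|_2\to\infty$. Off $I_1$, $\|a\|_2$ is a positive continuous function of $\omega_1$. The same holds for $b$. So if $\omega_1,\omega_2$ are bounded, $\kappa\le1$ keeps them away from $I_1,I_2$.

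Suppose instead that $\omega_2\to\infty$ with $z$ bounded. Then $g\to0$, $\|b\|_2\ge c|g|$, and $\omega_1=z+1/g-\omega_2$ is bounded. The Cauchy transform of $\mu_1$ has no zero off $I_1$, so $\omega_1$ approaches $I_1$. The displayed formula then gives $\kappa\to\infty$. The case $\omega_1\to\infty$ is the same, and the claim follows.

Let $\mathcal H$ be an open half plane disjoint from $\mathcal S$ whose boundary contains $z_*\in\mathcal S$. Over $\mathcal H$ these solutions have $|\chi|\le\kappa<1$, so the projection is a local homeomorphism, and hence a covering. It is not empty, since inverting the two Cauchy transforms at small $g$ gives solutions for large $z$. Thus there is a holomorphic solution on $\mathcal H$. By properness it has a limit point over $z_*$, at which $\kappa=1$. This is (R1).

Condition (R2) holds because $I_1$ and $z_*-I_2$ are perpendicular segments. The solution therefore extends across $z_*$. The function $\kappa=\|a\otimes b\|_2^2$ is subharmonic, is less than $1$ in $\mathcal H$, and equals $1$ at $z_*$. Hopf's lemma gives (R3).

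Only countably many supporting lines meet $\mathcal S$ in more than one point. For any other line, the analytic arc $\kappa=1$ through the point of contact is not straight, so its points of zero curvature are isolated. The solutions with $\kappa=1$, $\chi\ne1$, $\partial_z\kappa\ne0$ form a real analytic curve with countably many components. Hence (a) holds in all but countably many directions.

Finally, we may take $H,K$ diagonal with increasing entries. The supports being intervals, the pair then converges strongly, that is, in moments and in the norms of all polynomials. By \cite[Theorem 1.4]{CM14}, adjoining a Haar unitary to a strongly convergent family preserves strong convergence almost surely, with a free limit. So the eigenvalues eventually lie in any given neighbourhood of $\mathcal S$. This gives (b) when the point of contact is unique.
\end{proof}

\appendix
\section{Appendix}

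Here Proposition \ref{Ploc} is proved. We first obtain two inequalities in the free product, and then transfer them to the random matrices.

\subsection{Inequalities in the free product}

Let two copies of $(M_N,\tau)$ act on their free product Hilbert space, with $a,a'$ in the first copy and $b,b'$ in the second. Let $P,P'$ project on the words beginning with a centred letter from the first and second copy respectively. Then $PP'=0$, and for $y,y'$ in the two copies
\begin{equation}\label{proj}
(1-P)y(1-P)=\tau(y)(1-P),\qquad(1-P')y'(1-P')=\tau(y')(1-P').
\end{equation}
For $x=(v,w)$ put $Mx=(w-av,bw-v)$ and $M'x=(-a'v,b'w)$.

\begin{lemma}\label{LA}
For each $\epsilon>0$ there is $C_\epsilon$ such that, for all large $N$, all Hermitian contractions $y,y'$ and all $x,x_1$,
\begin{gather}
|\langle v,(y-\tau(y))v\rangle|+|\langle w,(y'-\tau(y'))w\rangle|\le\epsilon\|x\|^2+C_\epsilon\|Mx\|^2,\label{A1}\\
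\|x_1\|^2\le\epsilon\|x\|^2+C_\epsilon\big(\|Mx_1\|^2+\|Mx+M'x_1\|^2\big).\label{A2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose not, and take an ultraproduct of normalized counterexamples with $C_\epsilon,N\to\infty$. The relations (\ref{proj}) persist, and $\gamma$, $\lambda$, $1-\chi$ remain non-zero. It is enough to prove two statements there: $Mx=0$ implies $v\in{\rm ran}\,P'$ and $w\in{\rm ran}\,P$; and $Mx_1=0=Mx+M'x_1$ implies $x_1=0$.

Consider more generally $w=av+f$ and $v=bw+g$, with $f\in{\rm ran}\,P$ and $g\in{\rm ran}\,P'$. Put
$$
w_+=Pw,\qquad v_+=P'v,\qquad w_-=w-w_+,\qquad v_-=v-v_+.
$$
By (\ref{proj}), $a^*$ maps ${\rm ran}(1-P)$ isometrically into ${\rm ran}\,P$. So $w_-=(1-P)aPv$ satisfies $\|w_-\|\le\|Pv\|\le\|v_-\|$. By symmetry $\|v_-\|\le\|w_-\|$. Equality throughout forces $v_-=a^*w_-$ and $w_-=b^*v_-$. Hence
\begin{equation}\label{A3}
w_+=av_++(aa^*-1)w_-+f,\qquad v_+=bw_++(bb^*-1)v_-+g.
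\end{equation}
Note that $v_+,w_-\in{\rm ran}(1-P)$ and $w_+,v_-\in{\rm ran}(1-P')$, so that (\ref{proj}) evaluates the inner products below.

First take $f=g=0$. Put $r=\|w_-\|^2$, $\alpha=\langle w_-,v_+\rangle$ and $\beta=\langle v_-,w_+\rangle$, with the inner product linear in the second argument. Pairing (\ref{A3}) with $v_-$ and $w_-$ gives
$$
\beta=a_2\alpha+a_3r,\qquad\alpha=b_2\beta+b_3r.
$$
Adding the squared norms of the two equations (\ref{A3}), and substituting the solution for $\alpha,\beta$, gives
$$
0=(a_4+b_4-2)r+2\re(a_3\alpha+b_3\beta)=\gamma r.
$$
So $r=0$, which is the first statement.

Apply it to $x_1=(v_1,w_1)$. Then $f=a'v_1\in{\rm ran}\,P$ and $g=b'w_1\in{\rm ran}\,P'$, so (\ref{A3}) holds for $x$. From $v_1=bw_1$ and $w_1=av_1$ we get
$$
\langle v_1,w_-\rangle=\bar b_2\langle w_1,v_-\rangle,\qquad\langle w_1,v_-\rangle=\bar a_2\langle v_1,w_-\rangle.
$$
Both vanish, as $\chi\ne1$. Pairing (\ref{A3}) with $w_1$ and $v_1$ now gives
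$$
\langle w_1,w_+\rangle=\langle v_1,v_+\rangle,\qquad\langle v_1,v_+\rangle=\langle w_1,w_+\rangle+\lambda\|w_1\|^2.
$$
Hence $w_1=0$, and so $x_1=0$.
\end{proof}

\subsection{Transfer to the random matrices}

Realize the second copy as $uM_Nu^*$, with $u$ a Haar unitary free from $M_N$. For fixed $y,y'$ and a fixed choice of signs, each of (\ref{A1}) and (\ref{A2}) says that $\mathcal P(u)\le0$. Here $\mathcal P$ is a fixed self-adjoint polynomial in $u,u^*$ and bounded elements of $M_N\otimes M_4$.

Parraud \cite[Theorem 1.1]{Pa22} proves that for such $\mathcal P$, and for $f$ bounded together with its first six derivatives,
$$
\big|\langle\tau f(\mathcal P(U))\rangle-\tau f(\mathcal P(u))\big|\le C(\log N)^2/N^2.
$$
Take $f\ge0$ vanishing on $(-\infty,0]$ and equal to $1$ on $[\epsilon/2,\infty)$. It follows that the largest eigenvalue of $\mathcal P(U)$ has median at most $\epsilon/2$. This eigenvalue is a Lipschitz function of $U$ in the Frobenius norm. Such functions on $U(N)$ have Gaussian tails on the scale $N^{-1/2}$ \cite[Theorem 5.17]{Me19}, so it is at most $\epsilon$ with probability $1-O(e^{-cN})$.

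After renaming constants and replacing $w$ by $Uw$, we conclude that with this probability (\ref{A1}) and (\ref{A2}) hold for the matrices $M(0),M'(0)$ of Section \ref{S2}. This is so simultaneously for any fixed finite collection of $\epsilon,y,y'$.

We now prove by induction on $k$ that the $v_j$ are independent, and that $|T|$ is as small as we please when $\delta$ is small enough. The case $k=1$ is clear. Let $\Phi=\binom VW$ and $T$ belong to $k-1$ zeros, so that $M[\Phi]=0$ and $\Phi$ is bounded. Let $z$ be a further zero. Write its kernel vector as $\Phi e+x$, where $e\in\mathbb C^{k-1}$ and $x=(v,w)$ has $V^*v=0$. Put $t=(z-T)e$ and $r=|z|+|T|$. Then
$$
M(z)x+\big(M'(0)\Phi+O(r)\big)t=0,\qquad M(0)\Phi t=O(r|t|).
$$
The first component of the first equation gives $|x|\le C(|v|+|t|)$. Apply (\ref{A2}) with $x_1=\Phi t$, noting that $|x_1|\ge|t|$. For any given $\epsilon_1>0$ this yields $|t|\le\epsilon_1|v|$, once $r$ is small enough.

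If $v=0$ then $t=0$, so $e=0$ and $x=0$, which is impossible. The new vector is thus independent of the earlier ones. The new column of $T$ above the diagonal has norm $|t|/|v|\le\epsilon_1$, and the induction is complete.

Finally $M(0)\Phi=O(|T|)$. Apply (\ref{A1}) to the vectors in the range of $\Phi$, and to the Hermitian and anti-Hermitian parts of the words defining $Y$. This makes $V^*yV-\tau(y)$ and $W^*y'W-\tau(y')W^*W$ as small as we please. Since $W^*W=V^*a^*aV+O(|T|)$ is then close to $1$, we obtain $|Y|<\epsilon$. This proves Proposition \ref{Ploc}.

\end{document}
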